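\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\overline\nabla}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\col}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\bg}{\mathbf g}
\newcommand{\eps}{\varepsilon}

\begin{document}

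\title[Fluctuations of Kac's system without cutoff]{Convergence rate for fluctuations of Kac's particle system without cutoff and application to very soft inverse power laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for Kac's particle approximation of the homogeneous Boltzmann equation without angular cutoff, for very soft potentials. The finite dimensional distributions of $\rho^N_t=\sqrt N(\mu^N_t-f_t)$ converge to those of the linearized fluctuating Boltzmann equation, at the optimal rate $N^{-1/2}$ against smooth functions. The result covers the repulsive potentials $r^{-q}$, $1<q<2$, and smooth initial densities with algebraic tails, arbitrarily far from equilibrium. It holds as long as the Boltzmann solution is regular. The proof compares the generators of the two fluctuation processes. The remainder is a quadratic statistic that has no exponential moments uniformly in the regularization. We control it scale by scale, using a large deviation bound on typical configurations and the entropy dissipation on the others.
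\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the fluctuations, as $N\to\infty$, of Kac's model of a spatially homogeneous gas \cite{Kac56}. The model is the Markov process $V_t=(V^1_t,\dots,V^N_t)$ on $\R^{3N}$ with generator
\begin{equation}\label{eq:gen}
L_N\Phi(V)=\frac1N\sum_{i<j}\int_{S^2}B(v_i-v_j,\sigma)\big(\Phi(V')-\Phi(V)\big)\dd\sigma .
\end{equation}
Here $V'$ is obtained from $V$ by replacing the pair $(v,w)=(v_i,v_j)$ with
\[
v'=\frac{v+w}2+\frac{|v-w|}2\sigma,\qquad w'=\frac{v+w}2-\frac{|v-w|}2\sigma .
\]
For molecules that repel through an inverse power of their distance,
\[
B(z,\sigma)=|z|^\gamma b(\theta),\qquad b(\theta)\asymp\theta^{-2-2s},
\]
where $\theta$ is the angle between $z$ and $\sigma$. The angular kernel is not integrable, so collisions occur at an infinite rate. The potential is called \emph{very soft} when $\gamma+2s\le0$. This is the regime adjacent to the Coulomb interaction, and $B$ is then also strongly singular at $z=0$.

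If the initial velocities are independent with density $f_0$, the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{V^i_t}$ should follow the Boltzmann equation
\begin{equation}\label{eq:boltz}
\partial_tf=Q(f,f),\qquad Q(F,g)(v)=\iint B\,\big(F(w')g(v')-F(w)g(v)\big)\dd\sigma\dd w .
\end{equation}
This law of large numbers is known as propagation of chaos. The next order is described by the fluctuation process
\[
\rho^N_t=\sqrt N(\mu^N_t-f_t).
\]
Since the work of Kac and McKean \cite{Kac73,McK}, it is expected to converge to the solution of the fluctuating Boltzmann equation
\begin{equation}\label{eq:spde}
\mathrm d\rho_t=\big(Q(f_t,\rho_t)+Q(\rho_t,f_t)\big)\dd t+\mathrm d\zeta_t ,
\end{equation}
where $\zeta$ is a Gaussian noise generated by the collisions. Our aim is to prove this for very soft potentials without cutoff, with a rate.

\subsection{Related works on fluctuations}
Central limit theorems for Kac-type systems were obtained by McKean \cite{McK}, Tanaka \cite{Tan}, Uchiyama \cite{Uch} and M\'el\'eard \cite{Mel}, among others. They concern Maxwellian model equations or integrable angular kernels. For the deterministic hard sphere gas, see \cite{BGSS} for short times and \cite{OAI} for the regular lifespan of the Boltzmann solution. A nonlinear stochastic Boltzmann equation is studied in \cite{Wu}.

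Without cutoff, the results we know of for three-dimensional Kac systems are laws of large numbers. Maxwell molecules are treated in \cite{MM} and hard potentials in \cite{Hey}. For soft potentials, Fournier and Mischler \cite{FM} proved propagation of chaos without a rate when $-2<\gamma<0$. Liu, Xu and Zhang \cite{LXZ} obtained a Wasserstein rate when $-1<\gamma<0$. For the Landau equation with Coulomb potential, which is a diffusion limit of \eqref{eq:boltz}, chaos was proved in \cite{FW1,Tab}. Feng and Wang \cite{FW2} recently made it quantitative by relative entropy.

The entropy method for singular mean field limits is due to Jabin and Wang \cite{JW}. It was applied to jump processes with bounded rates in \cite{LLN}, and to Gaussian fluctuations in \cite{WZZ}. Our starting point is the work of Cecchin and Nikolaev \cite{CN} on interacting diffusions. They apply the generator of the fluctuation process to the solution of the backward Kolmogorov equation of the limit. They then bound the resulting quadratic remainder by relative entropy, which gives the rate $N^{-1/2}$.

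\subsection{Our contribution}
We prove that
\[
\Big|\E\,\Phi\big(\rho^N_{t_1}(\varphi_1),\dots,\rho^N_{t_n}(\varphi_n)\big)-\E\,\Phi\big(\rho_{t_1}(\varphi_1),\dots,\rho_{t_n}(\varphi_n)\big)\Big|\le\frac{C}{\sqrt N}
\]
for smooth $\Phi$ and $\varphi_l$, when $\frac12<s<1$ and $-3<\gamma\le-2s$. To our knowledge, this is the first central limit theorem for Kac's system with a non-Maxwellian kernel without cutoff. As a step, we bound the relative entropy of the $N$-particle law with respect to $f_t^{\otimes N}$ uniformly in $N$. The whole range of $\gamma$ lies outside \cite{LXZ}, and $\gamma\le-2$ also lies outside \cite{FM}.

We follow the generator comparison of \cite{CN}. There the remainder has a bounded kernel in the cases where the optimal rate is reached. Here boundedness fails for two reasons.
\begin{enumerate}
\item The kernel of the remainder behaves like $|v-w|^{\gamma+2}$ near the diagonal.
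\item The evolution of the entropy involves the ratio $f(v')f(w')/f(v)f(w)$. This is very large when two fast particles collide and one of them almost stops.
\end{enumerate}
We split both singularities into dyadic pieces. Each piece has the required exponential moment once it is truncated at a suitable height. On the configurations where the truncation acts, we pay for that piece with the entropy dissipated by the same collisions. The costs are summable because $\gamma>-3$ in the first case and $\gamma<-1$ in the second.

Absorbing error terms into the dissipation is a familiar device; see \cite{JM,FW2}. What we add is a way to do so depending on the scale and on the configuration, which needs no coercivity estimate. The shortest scales are handled by the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\subsection{Perspectives}
We do not treat $\gamma+2s>0$, nor initial data with Gaussian tails, and our constants depend on the time horizon. The algebraic tail is used because it persists from above and below along \eqref{eq:boltz}, with the same exponent, together with bounds on $\nabla\log f$ and $\nabla^2\log f$. Removing these restrictions seems to require further ideas.

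\subsection{Organization of the paper}
Section~\ref{sec:setting} contains the assumptions and the results. Section~\ref{sec:pde} gives the estimates on \eqref{eq:boltz} and on its backward linearization. In Section~\ref{sec:entropy} we bound the entropy and the remainder. The generators are compared in Section~\ref{sec:proof}, and Section~\ref{sec:appl} discusses inverse power laws. The appendix states the probabilistic inequalities we use.

\section{Setting and main result}\label{sec:setting}

\subsection{Notation}
We write $\jp v=(1+|v|^2)^{1/2}$. The symbols $\lesssim$ and $\asymp$ hide constants that never depend on $N$ or on the regularization parameters. For a collision, set
\[
z=v-w,\qquad y=v'-v=w-w',\qquad \bn\psi=\psi(v')+\psi(w')-\psi(v)-\psi(w).
\]
Then $|y|=|z|\sin(\theta/2)$ and $y\cdot z=-|y|^2$. Fix $m>5$ and let $\omega(v)=\jp v^{-m}$. We use the norms
\[
\|g\|_k=\sup_v\frac1{\omega}\Big(\sum_{|\alpha|\le k}|\partial^\alpha g|^2\Big)^{1/2},\qquad
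\|g\|_*=\sup_v\jp v^4|g|,\qquad \cN(g)=\max_{|\alpha|\le2}\|\partial^\alpha g\|_* ,
\]
with essential suprema where needed. Relative entropy is denoted by $\mathcal H(\cdot|\cdot)$.

\subsection{Assumptions}
\begin{assumption}[Kernel]\label{ass:B}
We have $\frac12<s<1$ and $-3<\gamma\le-2s$. Moreover, $b(\theta)\asymp\theta^{-2-2s}$ on $(0,\pi/2]$, and $b=0$ on $(\pi/2,\pi]$.
\end{assumption}

The restriction to $\theta\le\pi/2$ is the usual symmetrization, and does not affect $\mu^N$. Note that $\gamma<-1$.

\begin{assumption}[Initial condition]\label{ass:f}
The initial velocities are independent, with a common density $f_0$ such that $\inf f_0/\omega>0$ and $\|f_0\|_3<\infty$.
\end{assumption}

Both assumptions are in force throughout.

\begin{proposition}\label{prop:f}
There are $T_*\in(0,\infty]$ and a classical solution of \eqref{eq:boltz} on $[0,T_*)$ such that, for every $T<T_*$,
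\begin{equation}\label{eq:reg}
\inf_{t\le T}\inf_v\frac{f_t}{\omega}>0,\qquad \sup_{t\le T}\|f_t\|_3<\infty .
\end{equation}
If $T_*<\infty$, then $\sup_{t<T_*}\cN(f_t)=\infty$.
\end{proposition}

This is the unique bounded solution of finite energy \cite{FG}. From now on $T<T_*$ is fixed, and constants may depend on $T$ and on the bounds \eqref{eq:reg}. In particular, $\nabla\log f$ and $\nabla^2\log f$ are bounded.

We record some elementary estimates. For $a>0$,
\begin{equation}\label{eq:rates}
\int B|y|^2\one_{|y|\le a}\dd\sigma\lesssim|z|^{\gamma+2s}(a\wedge|z|)^{2-2s},\qquad
\int B\one_{|y|>a}\dd\sigma\lesssim|z|^{\gamma+2s}a^{-2s}\one_{|z|>a}\le a^\gamma .
\end{equation}
If $|\nabla\psi|,|\nabla^2\psi|\le1$ and $0<a'<a$, then
\begin{equation}\label{eq:taylor}
|\bn\psi|\lesssim|y|(1\wedge|z|),\qquad
\Big|\int B\one_{a'<|y|\le a}\bn\psi\dd\sigma\Big|\lesssim\int B|y|^2\one_{|y|\le a}\dd\sigma .
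\end{equation}
Indeed, $\bn\psi=y\cdot(\nabla\psi(v)-\nabla\psi(w))+O(|y|^2)$, and by axial symmetry $y$ may be replaced by $-z|y|^2/|z|^2$ under the integral.

Set $B^\delta=B\one_{|y|>\delta}$ for $\delta\ge0$,\[
K^\delta_\psi(v,w)=\int B^\delta\,\bn\psi\dd\sigma,\qquad K_\psi=\lim_{\delta\downarrow0}K^\delta_\psi,\qquad \cL_F\psi(v)=\int K_\psi(v,w)F(w)\dd w .
\]
For $\|\psi\|_{W^{2,\infty}}\le1$, the bounds \eqref{eq:rates} and \eqref{eq:taylor} give
\begin{equation}\label{eq:K}
\begin{gathered}
|K^\delta_\psi|\lesssim|z|^{\gamma+2}\one_{|z|\le1}+\one_{|z|>1},\qquad \int B|\bn\psi|^2\dd\sigma\lesssim1,\\
\sup_v\int|K_\psi-K^\delta_\psi|(v,w)\,|F(w)|\dd w\lesssim\delta^{2-2s}\|F\|_* .
\end{gathered}
\end{equation}

\subsection{The particle system}
For $\delta>0$, the operator \eqref{eq:gen} with kernel $B^\delta$ is bounded, by \eqref{eq:rates}. It is also symmetric on $L^2(\R^{3N})$.

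As $\delta\downarrow0$, the associated Dirichlet forms increase to a closed form which is finite on $C_c^\infty$. By the monotone convergence theorem for forms \cite{Sim}, the semigroups converge strongly in $L^2$. Since $f_0^{\otimes N}\in L^2$ and $|V_t|=|V_0|$, the finite dimensional distributions converge. Their limit is Kac's process without cutoff, which we index by $\delta=0$.

Our results hold for all $N\ge2$ and all $\delta\ge0$ satisfying
\begin{equation}\label{eq:delta}
\delta^{2-2s}\le1/N .
\end{equation}

\subsection{Gaussian noise and solution to the SPDE}
The operator $\cL_{f_t}$ is the adjoint of the drift in \eqref{eq:spde}.

\begin{proposition}\label{prop:back}
For $t\le T$ and $\varphi\in W^{2,\infty}(\R^3)$, the equation
\[
\partial_\tau\varphi_\tau+\cL_{f_\tau}\varphi_\tau=0,\qquad\varphi_t=\varphi,
\]
has a unique solution $\varphi_\tau=P_{\tau,t}\varphi$ in $L^\infty(0,t;W^{2,\infty})$. It satisfies $\|P_{\tau,t}\varphi\|_{W^{2,\infty}}\lesssim\|\varphi\|_{W^{2,\infty}}$.
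\end{proposition}

Let $\xi$ be a white noise on $[0,T]\times\R^6\times S^2$. Let $\rho_0$ be an independent centered Gaussian field with $\E\rho_0(\varphi)^2=\operatorname{Var}_{f_0}\varphi$. The noise in \eqref{eq:spde} is
\[
\zeta_t(\varphi)=\int_0^t\!\!\int\bn\varphi\,\big(\tfrac12Bf_\tau(v)f_\tau(w)\big)^{1/2}\dd\xi .
\]

\begin{definition}\label{def:rho}
The mild solution of \eqref{eq:spde} is the Gaussian field
\[
\rho_t(\varphi)=\rho_0(P_{0,t}\varphi)+\int_0^t\!\!\int\bn(P_{\tau,t}\varphi)\,\big(\tfrac12Bf_\tau(v)f_\tau(w)\big)^{1/2}\dd\xi,\qquad\varphi\in W^{2,\infty}.
\]
\end{definition}

\subsection{Main result}
\begin{theorem}[Main result]\label{thm:main}
Let $t_1,\dots,t_n\in[0,T]$ and $\|\varphi_l\|_{W^{2,\infty}}\le1$ for $l=1,\dots,n$. For every $\Phi\in C^3(\R^n)$,
\[
\Big|\E\,\Phi\big((\rho^N_{t_l}(\varphi_l))_{l\le n}\big)-\E\,\Phi\big((\rho_{t_l}(\varphi_l))_{l\le n}\big)\Big|\le\frac C{\sqrt N}\max_{1\le k\le3}\|\nabla^k\Phi\|_\infty ,
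\]
where $C$ depends only on $n$, $B$, $m$, $T$ and the bounds \eqref{eq:reg}.
\end{theorem}

The rate is optimal. Already at $t=0$, it is attained by $\Phi=\sin$ whenever $\varphi$ has a nonzero third central moment under $f_0$.

Let $F_t$ denote the law of $V_t$.

\begin{theorem}\label{thm:H}
We have $\sup_{t\le T}\mathcal H(F_t\,|\,f_t^{\otimes N})\le C$, uniformly in $N$ and $\delta$.
\end{theorem}

\begin{corollary}\label{cor}
For $t\le T$, the $k$-particle marginal of $F_t$ is within $C\sqrt{k/N}$ of $f_t^{\otimes k}$ in total variation, and
\[
|\E\mu^N_t(\varphi)-f_t(\varphi)|\le CN^{-1}\|\varphi\|_{W^{2,\infty}} .
\]
If $\delta=\delta_N>0$ satisfies \eqref{eq:delta}, then $\rho^N\to\rho$ in law in the Skorokhod space $D([0,T];\mathcal S'(\R^3))$.
\end{corollary}

\section{Well-posedness of the limiting equations}\label{sec:pde}

We use Bernstein's method, which applies the maximum principle to a sum of squares of derivatives; see \cite{CDV} for other nonlocal equations. Integrals in $y$ are principal values.

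\subsection{Carleman form}
Fix $v$ and set $x=w'-v$. Then $x\perp y$ and $w=v+x+y$. The Carleman change of variables (see \cite{Sil}) reads
\[
B\dd\sigma\dd w=j(x,y)\dd S_{y^\perp}(x)\dd y,\qquad j=\frac{4|z|^{\gamma-1}b(\theta)}{|y|}\asymp|y|^{-3-2s}|x|^{\gamma+2s+1}\one_{|y|\le|x|},
\]
where $j$ depends only on $|x|$ and $|y|$. Put
\[
\kappa_F(v,y)=\int_{y^\perp}F(v+x)\,j(x,y)\dd S(x).
\]
This kernel is even in $y$. The identity $\int_{S^2}\int_{e^\perp}g\dd S\dd e=2\pi\int g(x)|x|^{-1}\dd x$ gives, for $\vartheta>2s$,
\begin{equation}\label{eq:kappa}
\int(|y|^\vartheta\wedge1)\,\kappa_{|F|}(v,y)\dd y\lesssim\int|F(v+x)||x|^{\gamma+2s}\dd x\lesssim\|F\|_* .
\end{equation}
The cancellation lemma of \cite{ADVW} states that, for a constant $c_b\in(0,\infty)$,
\begin{equation}\label{eq:cancel}
\iint B\,\big(F(w')-F(w)\big)\dd\sigma\dd w=c_b\,(|\cdot|^\gamma*F)(v).
\end{equation}
Hence $Q(F,g)=\cS_Fg+\cR(F,g)$, where
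\begin{align*}
\cS_Fg(v)&=\int_{|y|\le1}\kappa_F(v,y)\big(g(v+y)-g(v)-y\cdot\nabla g(v)\big)\dd y,\\
\cR(F,g)(v)&=\int_{|y|>1}\kappa_F(v,y)\big(g(v+y)-g(v)\big)\dd y+c_b\,g(v)\,(|\cdot|^\gamma*F)(v).
\end{align*}

\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item[(a)] For $2s<\vartheta\le2$, we have $|\cS_Fg(v)|\lesssim\|F\|_*\|g\|_{C^\vartheta(B_1(v))}$.
\item[(b)] We have $|\cR(F,g)|\lesssim\omega\,(\|F\|_*\|g\|_0+\|F\|_0\|g\|_*)$.
\item[(c)] Let $f>0$, let $\bg$ be smooth and vector valued, and set
\[
\Gamma(v)=\int_{|y|\le1}\kappa_f(v,y)\,|\bg(v+y)-\bg(v)|^2\dd y .
\]
Then $\cS_f|\bg|^2=2\bg\cdot\cS_f\bg+\Gamma$. If the first derivatives of $\psi$ are components of $\bg$, then $|\cS_F\psi|\lesssim\|F^2/f\|_*^{1/2}\,\Gamma^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:kappa}. So does (b), except for the contribution of $g(v+y)$ on the set where $\jp{v+y}<\jp v/2$. On this set $|y|\ge\jp v/2$. Conservation of energy gives $\jp{w'}\ge\jp v/2$, so $|x|^{\gamma+2s+1}\lesssim|x|\lesssim\jp{w'}$. Therefore
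\[
\kappa_{|F|}(v,y)\lesssim\|F\|_0\,\jp v^{-3-2s}\int_{y^\perp}\jp{v+x}^{1-m}\one_{\jp{v+x}\ge\jp v/2}\dd S(x)\lesssim\|F\|_0\,\omega(v).
\]
We conclude with $\|g\|_{L^1}\lesssim\|g\|_*$.

The identity in (c) is algebraic. For the inequality, Taylor's formula and Cauchy--Schwarz bound $|\cS_F\psi(v)|$ by
\[
\Big(\int_{|y|\le1}|y|^2\kappa_{F^2/f}\dd y\Big)^{1/2}\int_0^1\Big(\int_{|y|\le1}\kappa_f(v,y)\,|\bg(v+\lambda y)-\bg(v)|^2\dd y\Big)^{1/2}\dd\lambda .
\]
The form of $j$ gives $\kappa_f(v,y/\lambda)\lesssim\lambda^{3+2s}\kappa_f(v,y)$ for $\lambda\le1$. After rescaling $y$, the inner integral is thus $O(\Gamma)$.
\end{proof}

\begin{lemma}\label{lem:max}
Let $\varpi=1$ or $\varpi=\omega^2$, let $0\le\nu\le1$ and $f_t\ge0$. Let $u\ge0$ be smooth, with $a(t)=\sup_vu_t/\varpi$ finite and continuous. Suppose that
\[
(\partial_t-\nu\Delta-\cS_{f_t})u\le c(t)\,a(t)\,\varpi
\]
for a continuous function $c(t)\ge1+\|f_t\|_*$. Then $a(t)\le a(0)\exp(C\int_0^tc)$.
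\end{lemma}

\begin{proof}
For $\eta\in(0,1)$ put $\varpi_\eta=\varpi(1+\eta\jp v)$. By Lemma~\ref{lem:ops}(a), $|(\nu\Delta+\cS_f)\varpi_\eta|\le C_1c\,\varpi_\eta$ uniformly in $\eta$. Let $A'=(C_1+1)c\,(A+a)$ with $A(0)=a(0)+\eta$.

Then $A\varpi_\eta$ is a strict supersolution which exceeds $u$ initially and for large $|v|$. The operator $\nu\Delta+\cS_f$ is nonpositive at a global maximum, so there is no first touching point. Let $\eta\to0$ and apply Gronwall's lemma.
\end{proof}

\subsection{The Boltzmann equation}
\begin{proof}[Proof of Proposition~\ref{prop:f}]
For $0<\nu\le1$, consider $\partial_tf=\nu\Delta f+Q(f,f)$, with $f_0$ mollified at scale $\nu$. The mollification worsens the bounds of Assumption~\ref{ass:f} by factors $1+o(1)$ only.

By translation invariance, $Q$ obeys the Leibniz rule. By Lemma~\ref{lem:ops}(a),(b), it loses only $\vartheta<2$ derivatives in H\"older spaces with weight $\omega$. The equation is therefore semilinear parabolic. Duhamel's formula gives a smooth solution, with all norms $\|f\|_k$ finite, which continues as long as $\|f\|_3$ is bounded.

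While $f>0$, we have $\cR(f,f)\ge-C\cN(f)f$. Comparison with multiples of $\omega$ yields
\begin{equation}\label{eq:lower}
\inf\frac{f_t}\omega\ge\exp\Big(-C\int_0^t(1+\cN(f))\Big)\inf\frac{f_0}\omega ,
\end{equation}
so $f$ stays positive. Taylor's formula for a nonnegative function gives $|\nabla f|^2\lesssim f\,(f+\sup_{B_1(v)}|\nabla^2f|)$. Hence $\big\||\nabla f|^2/f\big\|_*\lesssim\cN(f)$.

Let $k\in\{2,3\}$ and $\bg=(\partial^\alpha f)_{|\alpha|\le k}$. Set $c_2=1+\cN(f)$ and $c_3=1+\|f\|_2$. We have
\[
(\partial_t-\nu\Delta-\cS_f)\partial^\alpha f=\sum_{0\ne\beta\le\alpha}\binom\alpha\beta\cS_{\partial^\beta f}\partial^{\alpha-\beta}f+\sum_{\beta\le\alpha}\binom\alpha\beta\cR(\partial^\beta f,\partial^{\alpha-\beta}f).
\]
By Lemma~\ref{lem:ops}(a),(b), every term on the right is $O(c_k\omega\|f\|_k)$, except the terms of the first sum with $|\alpha|=k$ and $|\beta|=1$. These are $O(\cN(f)^{1/2}\Gamma^{1/2})$ by Lemma~\ref{lem:ops}(c). Consequently
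\[
(\partial_t-\nu\Delta-\cS_f)|\bg|^2\le-\Gamma+C|\bg|\big(c_k\omega\|f\|_k+\cN(f)^{1/2}\Gamma^{1/2}\big)\le Cc_k\,\omega^2\|f\|_k^2 .
\]
Lemma~\ref{lem:max} now gives
\begin{equation}\label{eq:upper}
\|f_t\|_k\le\|f_0\|_k\exp\Big(C\int_0^tc_k\Big),\qquad k=2,3.
\end{equation}

Since $\cN\lesssim\|\cdot\|_2$, these bounds are uniform in $\nu$ on an interval whose length depends only on $\|f_0\|_2$. By Arzel\`a--Ascoli, and because $m>4$, a subsequence converges for the norm $\cN$, uniformly in time. The limit solves \eqref{eq:boltz} and is bounded in $\|\cdot\|_3$. It satisfies \eqref{eq:lower}, and \eqref{eq:upper} for $k=2$.

We restart from the end of the interval and iterate. As long as $\cN(f)$ is bounded, so is $\|f\|_2$, and the lengths of the steps are bounded below. This proves the proposition.
\end{proof}

\subsection{The backward flow}
\begin{proof}[Proof of Proposition~\ref{prop:back}]
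Write $\cL_F=\mathcal A_F+\mathcal J_F$, where
\[
\mathcal A_F\psi=\iint BF(w)\big(\psi(v')-\psi(v)\big)\dd\sigma\dd w,\qquad
\mathcal J_F\psi=\iint BF(w)\big(\psi(w')-\psi(w)\big)\dd\sigma\dd w .
\]
By \eqref{eq:cancel},
\[
\mathcal J_F\psi=\iint j(x,y)\,\psi(v+x)\big(F(v+x+y)-F(v+x)\big)\dd S(x)\dd y+c_b\,|\cdot|^\gamma*(F\psi).
\]
For $|y|\le1$ we symmetrize in $y$ and use \eqref{eq:kappa}. For $|y|>1$ we use \eqref{eq:rates} and \eqref{eq:kappa}. This gives
\begin{equation}\label{eq:J}
|\mathcal J_F\psi|\lesssim\|F\|_2\|\psi\|_\infty .
\end{equation}
In $\mathcal A_F$, replace $F(v+x+y)$ by $F(v+x)$ when $|y|\le1$. With $F^\sharp(v)=\sup_{B_1(v)}|\nabla F|$, we get
\begin{equation}\label{eq:A}
|\mathcal A_F\psi-\cS_F\psi|\lesssim\int_{|y|\le1}\kappa_{F^\sharp}(v,y)\,|y|\,|\psi(v+y)-\psi(v)|\dd y+\|F\|_*\|\psi\|_\infty .
\end{equation}

Mollify $\varphi$, and mollify $f$ in $(t,v)$; this preserves \eqref{eq:reg}. Add the term $\nu\Delta$ to the equation. By \eqref{eq:J}, \eqref{eq:A} and Lemma~\ref{lem:ops}(a), the new equation is a lower order perturbation of the backward heat equation. It thus has a smooth solution with bounded derivatives.

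Let $\bg=(\partial^\alpha\varphi_\tau)_{|\alpha|\le2}$. By translation invariance,
\[
\partial^\alpha\cL_f\varphi_\tau=\sum_{\beta\le\alpha}\binom\alpha\beta\cL_{\partial^\beta f}\,\partial^{\alpha-\beta}\varphi_\tau .
\]
There are three kinds of terms.
\begin{itemize}
\item If $\beta=0$, then $f^\sharp\lesssim f$. By \eqref{eq:J}, \eqref{eq:A} and Cauchy--Schwarz, the term is $\cS_f\partial^\alpha\varphi_\tau+O(\Gamma^{1/2}+\|\bg\|_\infty)$.
\item If $\beta=\alpha\ne0$, the term is $O(\|\bg\|_\infty)$ by \eqref{eq:K}.
\item If $|\beta|=1$ and $|\alpha|=2$, it is $O(\Gamma^{1/2}+\|\bg\|_\infty)$ by \eqref{eq:J}, \eqref{eq:A} and Lemma~\ref{lem:ops}(c).
\end{itemize}
Hence $(-\partial_\tau-\nu\Delta-\cS_f)|\bg|^2\lesssim\|\bg\|_\infty^2$. Lemma~\ref{lem:max}, in reversed time, gives the $W^{2,\infty}$ bound. We remove the regularizations by compactness, using \eqref{eq:K} for the small jumps.

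For uniqueness, let $\varphi_\tau$ be a solution with $\varphi_t=0$. The operator $\mathcal A_f$ is nonpositive at a global maximum, and $\mathcal A_f\jp\cdot$ is bounded because $2s>1$. Applying the maximum principle to $\pm\varphi_\tau-\eta\jp v$, using \eqref{eq:J} and letting $\eta\to0$, we obtain $\|\varphi_\tau\|_\infty\lesssim\int_\tau^t\|\varphi_{\tau'}\|_\infty\dd\tau'$. Thus $\varphi_\tau=0$.
\end{proof}

\section{Relative entropy and the remainder}\label{sec:entropy}

\noindent\emph{Throughout this section $\delta>0$, and \eqref{eq:delta} holds.}
\smallskip

We often omit the time index. Let $F$ denote the density of $V_t$, and set
\[
G=F/f^{\otimes N},\qquad H=\int F\log G,\qquad \ell=\bn\log f .
\]
A prime denotes evaluation at $V'$, so that $(f^{\otimes N})'=e^\ell f^{\otimes N}$. For a function $g$ of $V$, the pair $(i,j)$ and $\sigma$, write
\[
\col g=\frac1N\sum_{i<j}\iint B^\delta g\dd\sigma\dd V .
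\]
This integral is invariant under \emph{reversal} of the collision, that is, under $(V,\sigma)\mapsto(V',z/|z|)$. Reversal exchanges $V$ and $V'$, preserves $|z|$ and $|y|$, and changes the sign of $\bn\psi$.

Let $\Psi(x)=x-1-\log x$, and note that $\Psi(x)\ge(\sqrt x-1)^2$. The dissipation due to a set $\mathsf A$ of collisions is
\[
\cD(\mathsf A)=\col{F\,\Psi(G'/G)\,\one_{\mathsf A}} .
\]
For a symmetric kernel $k$, put $\bar k(v)=\int k(v,w)f(w)\dd w$ and $\bar{\bar k}=\int\bar kf$, and define
\[
S(k)=\frac1N\sum_{i\ne j}k(v_i,v_j),\qquad U(k)=S(k)-2\sum_i\bar k(v_i)+N\bar{\bar k}.
\]

\subsection{A truncated large deviation estimate}
\begin{lemma}\label{lem:U}
Suppose that $|k|\le A$, $\sup_v\int|k(v,w)|f(w)\dd w\le\eps$ and $\iint k^2f\otimes f\le\eps^2$. Then, with $\Theta=\eps^2N/A$,
\[
\E\big[|U(k)|\wedge\Theta\big]\le C\eps(H+1).
\]
In particular, for bounded $k$ and $g$,
\begin{equation}\label{eq:bdd}
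\E|U(k)|\le C\|k\|_\infty(H+1),\qquad \E\,\rho^N(g)^2\le C\|g\|_\infty^2(H+1).
\end{equation}
\end{lemma}

\begin{proof}
Let $k_c(v,w)=k(v,w)-\bar k(v)-\bar k(w)+\bar{\bar k}$. Then $|U(k)-S(k_c)|\le3\eps$. Moreover, $|k_c|\le4A$, $\sup_v\int k_c^2f\le16A\eps$ and $\iint k_c^2f\otimes f\le\eps^2$.

By Theorem~\ref{thm:GLZ}, the probability under $f^{\otimes N}$ that $|S(k_c)|>x$ is at most
\[
C\exp\Big(-c\min\Big\{\frac{x^2}{\eps^2},\ \frac x\eps,\ \Big(\frac{x^2\Theta}{\eps^3}\Big)^{1/3},\ \Big(\frac{x\Theta}{\eps^2}\Big)^{1/2}\Big\}\Big).
\]
For $\eps\le x\le\Theta$ the minimum equals $x/\eps$. So $(|U(k)|\wedge\Theta)/\eps$ has a uniformly bounded exponential moment, and \eqref{eq:entineq} gives the claim.

For the first bound in \eqref{eq:bdd}, take $\eps=A$ and note that $|U(k)|\le4\Theta$. The second follows from Hoeffding's inequality and \eqref{eq:entineq}.
\end{proof}

\subsection{Close velocities}
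Let $r_0$ be the largest dyadic number in $(0,1]$ with $Nr_0^4\le16$. Given $\psi$, define
\begin{gather*}
k^{\rm in}=K^\delta_\psi\one_{|z|\le r_0},\qquad k^{\rm mid}=K^\delta_\psi\one_{r_0<|z|\le1},\\
I=\col{|F-F'|\,|\bn\psi|\,\one_{|z|\le r_0}},\qquad I_0=\col{F|y|^2|z|^2\one_{|z|\le r_0}} .
\end{gather*}
By reversal, $|\E S(k^{\rm in})|\le I$.

\begin{lemma}\label{lem:near}
If $|\nabla\psi|,|\nabla^2\psi|\le1$ and $\eta\in(0,1)$, then
\[
\E|U(k^{\rm mid})|+\E|U(k^{\rm in})-S(k^{\rm in})|+I+I_0\le\eta\,\cD(|z|\le1)+C_\eta(H+1).
\]
\end{lemma}

\begin{proof}
For $|z|\le1$, \eqref{eq:taylor} gives $|\ell|+|\bn\psi|\lesssim|y||z|$. Also
\[
\sqrt{F'}-\sqrt F=\sqrt F\big(\sqrt{G'/G}-1\big)+\sqrt{F'}\big(1-e^{-\ell/2}\big).
\]
Multiplying by $(\sqrt F+\sqrt{F'})|\bn\psi|$ and using Young's inequality, we obtain
\begin{equation}\label{eq:young}
|F-F'|\,|\bn\psi|\le\eta F\,\Psi(G'/G)+C_\eta(F+F')|y|^2|z|^2\qquad\text{for }|z|\le1 .
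\end{equation}

\emph{Step 1: one intermediate scale.} Let $r\in(r_0,1]$ be dyadic, so that $Nr^4>16$. Let $\mathsf A_r=\{r/2<|z|\le r\}$, $k=K^\delta_\psi\one_{\mathsf A_r}$ and $U=U(k)$. Since $f$ is bounded,
\[
|k|\lesssim r^{\gamma+2},\qquad \sup_v\int|k|f\lesssim r^{\gamma+5},\qquad \iint k^2f\otimes f\lesssim r^{2\gamma+7}.
\]
Thus Lemma~\ref{lem:U} applies with $A=Cr^{\gamma+2}$, $\eps=rA$ and $\Theta=Nr^2A$.

Let $\chi$ be odd and $1$-Lipschitz, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then
\[
|U|\le2(|U|\wedge\Theta)+U\chi(U/\Theta).
\]
Let $U_{ij}$ be $U$ with all terms containing $v_i$ or $v_j$ deleted, and set $\chi_{ij}=\chi(U_{ij}/\Theta)$. This cutoff is unchanged by a collision of the pair $(i,j)$.

We have $|U-U_{ij}|\le8A\le\Theta/2$. Hence $\chi(U/\Theta)$ and all the $\chi_{ij}$ vanish outside the event $\Omega_r=\{|U|\ge\Theta/2\}$, and $|\chi(U/\Theta)-\chi_{ij}|\le8A/\Theta$. Furthermore, $|U-S(k)|\lesssim Nr^{\gamma+5}\lesssim\Theta$ and $NA^2/\Theta=\Theta/(Nr^4)\le\Theta$. It follows that
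\[
U\chi(U/\Theta)\le\frac1N\sum_{i\ne j}k(v_i,v_j)\chi_{ij}+C\Theta\one_{\Omega_r}.
\]
By reversal and \eqref{eq:young}, the sum on the right has expectation
\begin{align*}
\col{(F-F')\,\bn\psi\,\chi_{ij}\one_{\mathsf A_r}}
&\le\eta\,\cD(\mathsf A_r)+2C_\eta\col{F\,|\chi_{ij}|\,|y|^2|z|^2\one_{\mathsf A_r}}\\
&\le\eta\,\cD(\mathsf A_r)+C_\eta'\,Nr^{\gamma+4}\,\mathbb P(\Omega_r).
\end{align*}
Now $Nr^{\gamma+4}\asymp\Theta$ and $\Theta\one_{\Omega_r}\le2(|U|\wedge\Theta)$. Lemma~\ref{lem:U} therefore gives
\[
\E|U|\le\eta\,\cD(\mathsf A_r)+C_\eta\,r^{\gamma+3}(H+1).
\]
Since $\gamma>-3$, summation over $r$ yields
\[
\E|U(k^{\rm mid})|\le\eta\,\cD(r_0<|z|\le1)+C_\eta(H+1).
\]

\emph{Step 2: the inner scale.} Apply \eqref{eq:bdd} to the kernel $\one_{|z|\le r_0}$. This gives
\[
I_0\lesssim r_0^{\gamma+4}\,\E S(\one_{|z|\le r_0})\lesssim r_0^{\gamma+4}(Nr_0^3+H+1)\lesssim H+1,
\]
because $\gamma+7>4$. By \eqref{eq:young} and reversal, $I\le\eta\,\cD(|z|\le r_0)+2C_\eta I_0$.

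Finally, for $k=k^{\rm in}$,
\[
U(k)-S(k)=-2\sqrt N\,\rho^N(\bar k)-N\bar{\bar k}.
\]
Here $|\bar k|\lesssim r_0^{\gamma+5}\lesssim N^{-1/2}$. By reversal,
\[
|\bar{\bar k}|=\frac12\Big|\iiint B^\delta\one_{|z|\le r_0}(1-e^\ell)\,\bn\psi\,f(v)f(w)\dd\sigma\dd v\dd w\Big|\lesssim r_0^{\gamma+7}\lesssim\frac1N .
\]
We conclude by \eqref{eq:bdd}.
\end{proof}

\subsection{Large velocities}
A collision conserves $\jp v^2+\jp w^2$. It therefore changes $\jp v\vee\jp w$ by a factor of at most $\sqrt2$. Since $f\asymp\omega$,
\[
e^\ell\asymp\Big(\frac{\jp v\wedge\jp w}{\jp{v'}\wedge\jp{w'}}\Big)^m .
\]
Fix $\ell_0>0$ so large that $\ell>\ell_0$ forces the ratio in brackets to be at least $2$. Such collisions satisfy
\[
|y|\ge\tfrac12(\jp v\wedge\jp w)\ge1,\qquad |z|>1 .
\]
Define $\Lambda^{\rm high}(v,w)=\int B^\delta(e^\ell-1)\one_{\ell>\ell_0}\dd\sigma$.

\begin{lemma}\label{lem:high}
We have $\frac12\E\,U(\Lambda^{\rm high})\le\cD(|z|>1)+C(H+1)$.
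\end{lemma}

\begin{proof}
For dyadic $R\ge2$, let
\[
\mathsf B_R=\{\ell>\ell_0,\ R\le\jp v\wedge\jp w<2R\},\qquad k_R=\int B^\delta(e^\ell-1)\one_{\mathsf B_R}\dd\sigma\ge0 .
\]
Let $\mathrm dS$ be the surface measure on the sphere described by $v'$ and $w'$. On $\mathsf B_R$ we have $|z|\ge|y|\ge R/2$, so
\[
B\dd\sigma\asymp|z|^{\gamma+2s}|y|^{-2-2s}\dd S\lesssim R^{\gamma-2}\dd S,\qquad e^\ell\lesssim R^m\big(\omega(v')+\omega(w')\big).
\]
The integral of $\omega$ over a sphere is bounded uniformly over all spheres. Hence
\begin{equation}\label{eq:kR}
k_R\lesssim R^{m+\gamma-2}\,\one_{\jp v\ge R}\one_{\jp w\ge R}.
\end{equation}
Set $p=\int_{\jp v\ge R}f\asymp R^{3-m}$, and let $N_R$ be the number of particles with $\jp{v_i}\ge R$. By \eqref{eq:kR}, Lemma~\ref{lem:U} applies with $\eps=CR^{1+\gamma}$, $A=\eps/p$ and $\Theta=\eps Np$.

On $\{N_R\le2Np\}$ we have $|U(k_R)|\le9\Theta$. This event thus contributes at most $C\eps(H+1)$.

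On $\{N_R>2Np\}$ we have $U(k_R)\le S(k_R)+\eps N_R$, since $\bar k_R\ge0$ and $\bar{\bar k}_R\le\eps p$. To bound $S(k_R)$, note that $\Psi(\lambda x)\ge0$ is equivalent to $\Psi(x)\ge(1-\lambda)x+\log\lambda$. Take $x=G/G'$ and $\lambda=e^{-\ell}$. As $F'x=Fe^\ell$, we obtain
\[
F(e^\ell-1)\le F'\,\Psi(G/G')+F'\ell .
\]
Integrate this over $\mathsf B_R\cap\{N_R>2Np\}$ and reverse the collisions. The first term on the right gives at most $\cD(\mathsf B_R^*)$, where $\mathsf B_R^*$ is the set of reversed collisions.

In the second term, $\ell\lesssim\log R$ and $|y|\ge R/2$. Also $\jp{v'}\vee\jp{w'}\ge R$ by conservation of energy, and $N_R(V')>2Np-2$. At most $NN_R(V')$ pairs contribute, each with rate $O(R^\gamma/N)$ by \eqref{eq:rates}. Thus
\[
\tfrac12\E\big[S(k_R)\one_{N_R>2Np}\big]\le\cD(\mathsf B_R^*)+CR^\gamma\log R\;\E\big[N_R\one_{N_R>2Np-2}\big].
\]

It remains to bound the last expectation. We have
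\[
N_R\one_{N_R>2Np-2}\le6+4\big(N_R-\tfrac32Np\big)_+ .
\]
Under $f^{\otimes N}$, the variable $N_R$ is binomial, so the expectation of $\exp\big(\frac12(N_R-\frac32Np)_+\big)$ is at most $1+\exp\big(Np(\sqrt e-\frac74)\big)\le2$. By \eqref{eq:entineq}, $\E[N_R\one_{N_R>2Np-2}]\lesssim H+1$.

Altogether,
\[
\tfrac12\E\,U(k_R)\le\cD(\mathsf B_R^*)+CR^{1+\gamma}(H+1).
\]
The sets $\mathsf B_R^*$ are disjoint and contained in $\{|z|>1\}$. Since $\gamma<-1$, we can sum over $R$.
\end{proof}

\subsection{The entropy bound}
\begin{proposition}\label{prop:H}
We have $\sup_{t\le T}H_t+\int_0^T\cD_t(|z|\le1)\dd t\le C$.
\end{proposition}

\begin{proof}
We first check that the integrals below converge. Since $L_N$ is bounded and symmetric, $e^{-C_{N,\delta}t}F_0\le F_t\le\sup F_0$. Hence $|\log G|\le C_{N,\delta}(1+\log\jp V)$. The conserved quantity $|V|$ has moments of every order less than $m-3$. By \eqref{eq:kR}, this covers the kernel
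\[
\Lambda(v,w)=\int B^\delta(e^\ell-1)\dd\sigma ,
\]
because $m+\gamma-2<m-3$.

We may thus compute
\[
\frac{\mathrm dH}{\mathrm dt}=\col{F\log(G'/G)}-\E\sum_i\frac{Q(f,f)}f(V^i_t).
\]
Write $\log x=x-1-\Psi(x)$. Since $FG'/G=F'e^{-\ell}$, reversal gives
\[
\col{F(G'/G-1)}=\col{F(e^\ell-1)}=\tfrac12\E S(\Lambda).
\]
Reversal also gives $\bar{\bar\Lambda}=0$. By \eqref{eq:rates} and \eqref{eq:taylor}, $Q(f,f)/f=\bar\Lambda+O(\delta^{2-2s})$ uniformly in $v$. In view of \eqref{eq:delta},
\begin{equation}\label{eq:dH}
\frac{\mathrm dH}{\mathrm dt}=-\cD(|z|\le1)-\cD(|z|>1)+\tfrac12\E\,U(\Lambda)+O(1).
\end{equation}

Now decompose
\[
\Lambda=K^\delta_{\log f}\one_{|z|\le1}+\Lambda^{\rm high}+\Lambda^{\rm b}.
\]
The kernel $\Lambda^{\rm b}$ is bounded. Indeed, for $|z|\le1$ it equals $\int B^\delta(e^\ell-1-\ell)\dd\sigma=O(|z|^{\gamma+4})$. For $|z|>1$, the jumps with $|y|<1$ contribute $O(|z|^{\gamma+2s})$, by \eqref{eq:rates} and \eqref{eq:taylor}. The remaining jumps have $\ell\le\ell_0$ and a bounded total rate.

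Apply Lemma~\ref{lem:near} to a multiple of $\log f$ with $\eta$ small, Lemma~\ref{lem:high} to $\Lambda^{\rm high}$, and \eqref{eq:bdd} to $\Lambda^{\rm b}$. Then \eqref{eq:dH} becomes
\[
\frac{\mathrm dH}{\mathrm dt}+\tfrac12\cD(|z|\le1)\le C(H+1).
\]
Since $H_0=0$, Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The remainder}
\begin{proposition}\label{prop:rem}
Let $(\psi_\tau)_{\tau\le T}$ be deterministic and measurable, with $\|\psi_\tau\|_{W^{2,\infty}}\le1$. Then
\[
\E\sup_{t\le T}\Big|\int_0^tU(K^\delta_{\psi_\tau})(V_\tau)\dd\tau\Big|\le C .
\]
\end{proposition}

\begin{proof}
The kernel $K^\delta_\psi\one_{|z|>1}$ is bounded by \eqref{eq:K}. By \eqref{eq:bdd}, Lemma~\ref{lem:near} and Proposition~\ref{prop:H}, it remains to treat $S_\tau=S(k^{\rm in})(V_\tau)$. We also know that $\int_0^T(I+I_0)\dd\tau\le C$.

Let $J_t$ be the sum of $\bn\psi_\tau$ over the collisions at times $\tau\le t$ with $|z|\le r_0$. Then
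\[
M_t=J_t-\tfrac12\int_0^tS_\tau\dd\tau
\]
is a martingale, and $\E M_T^2\lesssim\int_0^TI_0\dd\tau$.

The reversed process $(V_{T-t})$ is Markov, with collision rates $N^{-1}B^\delta F'/F$. Along it, each increment $\bn\psi$ has the opposite sign. Put
\[
\widehat S_\tau=\frac1N\sum_{i<j}\int B^\delta\,\frac{F'_\tau}{F_\tau}\,\bn\psi_\tau\,\one_{|z|\le r_0}\dd\sigma ,
\]
evaluated at $V_\tau$. Then
\[
\widehat M_t=-(J_T-J_{T-t})-\int_{T-t}^T\widehat S_\tau\dd\tau
\]
is a martingale for the reversed filtration. By reversal of the collisions,
\[
\E\widehat M_T^2=\int_0^T\col{F'|\bn\psi|^2\one_{|z|\le r_0}}\dd\tau\lesssim\int_0^TI_0\dd\tau .
\]
Adding the two decompositions eliminates $J$:
\[
\int_0^tS_\tau\dd\tau=-M_t-\widehat M_T+\widehat M_{T-t}-\int_0^t\big(\widehat S_\tau-\tfrac12S_\tau\big)\dd\tau .
\]
Since $\E|\widehat S_\tau-\frac12S_\tau|\le I$, the claim follows from Doob's inequality.
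\end{proof}

\section{Proof of the main result}\label{sec:proof}

We work with $\delta>0$ until the last proof. We first compute the generator of the fluctuation process on linear functionals.

\begin{lemma}\label{lem:lin}
Let $\psi_\tau$, $\tau\le t$, be bounded in $W^{2,\infty}$ and Lipschitz in time with values in $L^\infty$. Then, for $u\le t$,
\[
\rho^N_u(\psi_u)=\rho^N_0(\psi_0)+\int_0^u\rho^N_\tau\big(\partial_\tau\psi_\tau+\cL_{f_\tau}\psi_\tau\big)\dd\tau+M^\psi_u+R_u .
\]
Here $M^\psi$ is the compensated sum of the jumps $N^{-1/2}\bn\psi_\tau$, and
\[
\E\sup_{u\le t}|R_u|\lesssim N^{-1/2}\sup_\tau\|\psi_\tau\|_{W^{2,\infty}} .
\]
\end{lemma}

\begin{proof}
Normalize the supremum to be $1$. The collision drift of $\mu^N(\psi)$ is $S(K^\delta_\psi)/2N$. That of $f(\psi)$ is $\frac12\iint K_\psi\,f\otimes f$. Subtract the two, and subtract $(\mu^N-f)(\cL_f\psi)$. By \eqref{eq:K}, the result is
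\[
\frac1{2N}U(K^\delta_\psi)+O(\delta^{2-2s}).
\]
Multiply by $\sqrt N$, and use \eqref{eq:delta} and Proposition~\ref{prop:rem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\delta>0$]
Assume that the first three derivatives of $\Phi$ are bounded by $1$. Let $\psi_\tau$ be the $\R^n$-valued function with components $\one_{\tau\le t_l}P_{\tau,t_l}\varphi_l$. Define the martingale $X_\tau=\rho^N_0(\psi_0)+M^\psi_\tau$. By Proposition~\ref{prop:back} and Lemma~\ref{lem:lin},
\begin{equation}\label{eq:X}
\E\big|(\rho^N_{t_l}(\varphi_l))_{l\le n}-X_T\big|\lesssim N^{-1/2}.
\end{equation}

By Definition~\ref{def:rho}, the limit vector is the sum of $\rho_0(\psi_0)$ and an independent centered Gaussian vector of covariance $\int_0^T\Sigma_\tau\dd\tau$, where
\[
\Sigma_\tau=\frac12\iiint B\,\bn\psi_\tau\otimes\bn\psi_\tau\,f_\tau(v)f_\tau(w)\dd\sigma\dd v\dd w .
\]
Let $u(\tau,x)=\E\,\Phi(x+Z_\tau)$, with $Z_\tau$ centered Gaussian of covariance $\int_\tau^T\Sigma$. This function solves the backward Kolmogorov equation of the limit,
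\[
\partial_\tau u+\tfrac12\Sigma_\tau:\nabla^2u=0,\qquad u(T,\cdot)=\Phi .
\]
Its first three derivatives in $x$ are bounded.

Apply Dynkin's formula to $u(\tau,X_\tau)$. With $h=N^{-1/2}\bn\psi_\tau$, and $u$ evaluated at time $\tau$, the difference $\E\Phi(X_T)-\E u(0,X_0)$ equals
\[
\E\int_0^T\Big[\frac1N\sum_{i<j}\int B^\delta\big(u(X_\tau+h)-u(X_\tau)-h\cdot\nabla u(X_\tau)\big)\dd\sigma-\tfrac12\Sigma_\tau:\nabla^2u(X_\tau)\Big]\dd\tau .
\]
By \eqref{eq:K}, the matrix kernel $k=\int B^\delta\,\bn\psi\otimes\bn\psi\dd\sigma$ is bounded, and so is $\int B|\bn\psi|^3\dd\sigma$. By Taylor's formula, the bracket equals
\[
\tfrac12\Big(\frac{S(k)}{2N}-\Sigma_\tau\Big):\nabla^2u(X_\tau)+O(N^{-1/2}).
\]
Moreover,
\[
\frac{S(k)}{2N}-\Sigma_\tau=\frac{U(k)}{2N}+\frac{\rho^N_\tau(\bar k)}{\sqrt N}+O(\delta^{2-2s}).
\]
By \eqref{eq:bdd} and Proposition~\ref{prop:H}, the right-hand side is $O(N^{-1/2})$ in $L^1$. Hence
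\[
|\E\Phi(X_T)-\E u(0,X_0)|\lesssim N^{-1/2}.
\]

Finally, $X_0$ is a normalized sum of independent, bounded, centered vectors, with the covariance of $\rho_0(\psi_0)$. Lindeberg's replacement argument gives
\[
|\E u(0,X_0)-\E u(0,\rho_0(\psi_0))|\lesssim N^{-1/2}.
\]
Since $\E u(0,\rho_0(\psi_0))=\E\Phi((\rho_{t_l}(\varphi_l))_l)$, these two estimates and \eqref{eq:X} prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H} and Corollary~\ref{cor}, and the case $\delta=0$]
For $\delta>0$, Theorem~\ref{thm:H} is contained in Proposition~\ref{prop:H}. The bound on the marginals follows from the superadditivity of relative entropy and Pinsker's inequality. The $1/N$ bound follows by taking expectations in Lemma~\ref{lem:lin}, with $\psi_\tau=P_{\tau,t}\varphi$.

All these estimates, and that of Theorem~\ref{thm:main}, are uniform in $\delta$. For fixed $N$, the variable $\rho^N_t(\varphi)$ is a bounded continuous function of $V_t$, and relative entropy is lower semicontinuous. So the estimates pass to the limit $\delta\downarrow0$.

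For the convergence of processes, apply Lemma~\ref{lem:lin} to a time-independent Schwartz function $\varphi$. The drift $\rho^N_\tau(\cL_{f_\tau}\varphi)$ is bounded in $L^2$ by \eqref{eq:bdd}. The martingale has a bracket with bounded derivative, and jumps of size $O(N^{-1/2})$. The remainder tends to zero uniformly in time, in $L^1$.

By Aldous' criterion, $\rho^N(\varphi)$ is tight, with continuous limit points. Mitoma's theorem \cite{Mit} states that tightness for each test function implies tightness in $D([0,T];\mathcal S')$. Theorem~\ref{thm:main} identifies the limit.
\end{proof}

\section{Application to inverse power laws}\label{sec:appl}

For the repulsive potential $r^{-q}$ in three dimensions, the symmetrized kernel has
\[
\gamma=1-\frac4q,\qquad s=\frac1q .
\]
Assumption~\ref{ass:B} holds precisely when $1<q<2$. This is the open range between the Coulomb potential and the inverse square potential.

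Assumption~\ref{ass:f} holds for $f_0=h\,\omega$, whenever $h\in W^{3,\infty}$ is bounded away from zero and $f_0$ has mass one. This class is dense in $\mathcal P_2(\R^3)$, and involves no closeness to equilibrium.

\begin{corollary}
For every potential $r^{-q}$ with $1<q<2$, and every such $f_0$, the fluctuations of Kac's process without cutoff converge to the solution of \eqref{eq:spde}. The convergence holds at the rate $N^{-1/2}$, in the sense of Theorem~\ref{thm:main}, on every interval $[0,T]$ with $T<T_*$.
\end{corollary}

\begin{remark}
By Proposition~\ref{prop:f}, the time $T_*$ can be finite only if the Boltzmann solution blows up in the norm $\cN$, which does not depend on $m$. Blow-up of smooth, sufficiently decaying solutions for inverse power laws was ruled out by Imbert, Silvestre and Villani \cite{ISV}; see also the regularity estimates in \cite{HST}. We do not rework their argument for a given tail exponent $m$. For this reason our statements are made on $[0,T_*)$, and none of them depends on that result.
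\end{remark}

\appendix
\section{Two probabilistic inequalities}

For probability measures $F,F^0$, a measurable function $Z\ge0$ and $\lambda>0$, the entropy inequality reads
\begin{equation}\label{eq:entineq}
\int Z\dd F\le\frac1\lambda\Big(\mathcal H(F|F^0)+\log\int e^{\lambda Z}\dd F^0\Big).
\end{equation}

The next result is the inequality of Gin\'e, Lata\l a and Zinn \cite[Section~3]{GLZ} for identically distributed variables. We have bounded the operator norm of the kernel by its $L^2$ norm.

\begin{theorem}\label{thm:GLZ}
Let $X_1,\dots,X_N$ be independent with law $f$. Let $h$ be bounded and symmetric, with $\int h(v,w)f(\mathrm dw)=0$ for all $v$. Set $a=\|h\|_{L^2(f\otimes f)}$ and $a_1^2=\sup_v\int h(v,w)^2f(\mathrm dw)$. There are universal constants $c,C>0$ such that, for all $x>0$,
\[
\mathbb P\Big(\Big|\frac1N\sum_{i\ne j}h(X_i,X_j)\Big|>x\Big)\le C\exp\Big(-c\min\Big\{\frac{x^2}{a^2},\ \frac xa,\ \Big(\frac{Nx^2}{a_1^2}\Big)^{1/3},\ \Big(\frac{Nx}{\|h\|_\infty}\Big)^{1/2}\Big\}\Big).
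\]
\end{theorem}

\end{document}
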